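\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\GT}{\mathbb{GT}}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ii}{\mathbf i}
\newcommand{\vn}{\varnothing}
\newcommand{\Y}{\mathsf Y}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\m}{\mathfrak m}

\title[Fourier transform for Macdonald polynomials as $N\to\infty$]
{Fourier transform for Macdonald polynomials in many variables with
applications to fusion rules}
\author{Claude}
\date{Autonomous unpublished manuscript}

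\begin{document}

\begin{abstract}
Normalized Macdonald polynomials encode a random $N$--tuple of integers by a
symmetric function. We prove that the Law of Large Numbers and the Central Limit
Theorem for the tuple are equivalent to convergence of the polynomials which
interpolate the logarithm of this function near the principal specialization.
Low, fixed and high temperature are treated together. The same proof handles
products of random matrices at general $\beta$ and the fluctuations of discrete
particle systems at high temperature.

As an application we find the limit shape and prove Gaussian fluctuations for
the fusion product of two representations of $U(N)$ at level proportional to $N$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General theorem}

Macdonald polynomials $P_\la(x_1,\dots,x_N;q,t)$, see \cite[Chapter VI]{Mac},
form a basis of symmetric Laurent polynomials. They are labelled by the set
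$\GT_N$ of signatures, that is, of integer vectors
$\la=(\la_1\ge\dots\ge\la_N)$. At $q=t$ they are the characters $s_\la$ of
$U(N)$, and the limit $q\to1$ with $t=q^\theta$ gives Jack polynomials. Put
\[
 \xi^\la=\bigl(q^{\la_i}t^{1-i}\bigr)_{i=1}^N,\qquad
 \hat P_\la(x)=\frac{P_\la(x)}{P_\la(\xi^\vn)} .
\]
We view $\xi^\la$ as a configuration of $N$ particles. The \emph{generating
function} of a random signature is $\E\,\hat P_\la(x)$.

Natural operations on signatures act simply on this function. Tensor products
multiply generating functions, and restrictions freeze some of the variables. To
get limit theorems out of this, one has to answer the following question.
\emph{Which property of the generating function is equivalent to the Law of
Large Numbers (LLN) and the Central Limit Theorem (CLT) for the particles as
$N\to\infty$?}

For characters normalized at $(1,\dots,1)$ the answer is due to Bufetov and
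Gorin \cite{BG1,BG2,BG3}: it is convergence of the rescaled derivatives of the
logarithm at that point. Huang \cite{H} extended it to Jack polynomials with
fixed $\theta$. At high temperature, when $\theta N$ stays bounded, the LLN was
characterized by Benaych-Georges, Cuenca and Gorin \cite{BCG} for continuous
systems and by Cuenca and Do{\l}\k{e}ga \cite{CD} for discrete ones. The CLT for
continuous systems was recently treated by Xu \cite{Xu}. As far as we know, the
question remained open in three cases: for Macdonald polynomials themselves, for
the degeneration which describes products of random matrices at general
$\beta=2\theta$, and for fluctuations of discrete systems at high temperature.
Theorem \ref{Th_main} settles all three.

The first difficulty is to find the right statement. The coordinates of
$\xi^\vn$ fill an interval, and derivatives of the generating function at this
point are not polynomial moments of the particles. We use instead the
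self--duality \cite[VI.(6.6)]{Mac}
\begin{equation}\label{eq_duality}
 \hat P_\la(\xi^\mu)=\hat P_\mu(\xi^\la).
\end{equation}
It shows that the moments of degree at most $R$ carry the same information as
the values of the generating function at the points $\xi^\mu$, where $\mu$ is a
partition with $|\mu|\le R$. The Taylor polynomial of the logarithm is
therefore replaced by its interpolation polynomial at these points. We assume
that $t^N$ converges, while $q$ may tend to $1$ at any speed or stay fixed.

\subsection{Application to fusion rules}

Fix a level $K\ge1$, set $q=t=\exp\bigl(\frac{2\pi\ii}{N+K}\bigr)$, and let
$\mathcal A=\{\la\in\GT_N:\la_1-\la_N\le K\}$. The \emph{fusion coefficients}
$\mathcal N_{\la'\la''}^{\la}$, with all three indices in $\mathcal A$, replace
the Littlewood--Richardson coefficients for quantum groups at roots of unity and
in the Verlinde formula, see e.g.\ \cite{GW}. They are non-negative integers,
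vanish unless $\sum\la_i=\sum\la'_i+\sum\la''_i$, and satisfy
\begin{equation}\label{eq_fusion}
 s_{\la'}(x)s_{\la''}(x)=\sum_{\la\in\mathcal A}\mathcal N_{\la'\la''}^\la s_\la(x)
\end{equation}
whenever the $x_i$ are distinct and have a common non-zero $(N+K)$th power. The
outcome of the fusion of $\la'$ and $\la''$ is the random signature with law
\begin{equation}\label{eq_fusion_prob}
 \mathrm{Prob}(\la)=\mathcal N_{\la'\la''}^\la\frac{d_\la}{d_{\la'}d_{\la''}},
 \qquad
 d_\la=\prod_{i<j}\frac{\sin\frac{\pi(\la_i-\la_j+j-i)}{N+K}}{\sin\frac{\pi(j-i)}{N+K}}.
\end{equation}

For a measure $\m$ with moments $\m_k$ and a number $\gamma$, define a sequence
$\nu(\m)=(\nu_k)$ by
\begin{equation}\label{eq_nu}
 \sum_{k\ge1}\nu_ks^{-k}=
 \frac{\exp\bigl(\gamma\sum_{k\ge1}\m_ks^{-k}\bigr)-1}{1-e^{-\gamma}} .
\end{equation}
We regard the free multiplicative convolution $\boxtimes$ of \cite{V} as a
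polynomial operation on sequences of moments.

\begin{theorem}\label{Th_fusion}
Let $N\to\infty$ and $\frac N{N+K}\to\omega\in(0,1)$, and put
$\gamma=2\pi\ii\omega$. Take $\la',\la''\in\mathcal A$ such that the empirical
measures of $\xi^{\la'}$ and $\xi^{\la''}$ converge weakly to measures $\m'$ and
$\m''$ on the unit circle. Let $\la$ have law \eqref{eq_fusion_prob}. Then the
empirical measure of $\xi^\la$ converges weakly in probability to the
deterministic measure $\m$ characterized by
\[
 \nu(\m)=\nu(\m')\boxtimes\nu(\m'').
\]
The variables $\sum_i(\xi_i^\la)^k-\E\sum_i(\xi_i^\la)^k$, $k\in\mathbb Z$,
converge jointly, in the sense of moments, to a Gaussian family.
\end{theorem}

Theorem \ref{Th_product} gives the corresponding statements for the structure
constants of Macdonald and Jack polynomials and for general $\beta$ matrix
products, with a formula for the covariance. Positivity of these operations is
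not known for general parameters and we do not prove it. In those cases the
statements concern moments of possibly signed distributions.

\subsection{Methodology and organization}

The main idea comes from \cite{BG3}. Operators diagonalized by the polynomials
express cumulants of the particles through coefficients of the logarithm. There
are as many equations as unknowns, and the system is a small perturbation of a
triangular one. Hence it can be solved, and a CLT known for any reason yields
the asymptotics of a generating function for which no formula is available.

We implement this idea with two changes. First, we write the operators in power
sums, conjugate them by the leading part of the generating function, and
rescale. They become holomorphic in one small parameter, and their first order
terms are linear in creation and annihilation operators. This replaces the
combinatorial estimates of cumulants and makes the temperature irrelevant.
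Second, interpolation mixes coefficients of different orders, so we solve for
all of them at once by the inverse function theorem.

Section \ref{Sec_one} states and proves the correspondence. Section
\ref{Sec_ext} extends it to several levels and to particles on the unit circle.
Section \ref{Sec_appl} contains the applications.

\subsection{Related articles}

Our operators are a form of the Lax operator of Nazarov and Sklyanin \cite{NS};
we derive the formulas that we need. Its Jack version was first applied to
random partitions by Moll \cite{Moll}, to whom the semiclassical point of view
and the use of Wiener--Hopf factorization in this subject are due. Huang
\cite{H} combined that operator with the inversion argument of \cite{BG3}, also
in power sum coordinates. For Jack polynomials with fixed $\theta$ we recover
his characterization. The map \eqref{eq_nu} is a multiplicative version of the
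passage to Perelomov--Popov measures in \cite{BG1}.

Products of invariant complex matrices are covered by free probability
\cite{V,CMSS}, and Gorin and Sun \cite{GS} gave sufficient conditions for their
CLT in terms of multivariate Bessel generating functions. The general $\beta$
product was defined by Gorin and Marcus \cite{GM}, who studied $\beta\to\infty$
at fixed $N$. Gaussian fluctuations for several classes of Macdonald processes
\cite{BC} were obtained in \cite{Ahn} by difference operators and in \cite{GH}
by dynamical loop equations.

\section{One--level theorem}\label{Sec_one}

\subsection{Formulation}

We use two numbers $a,b$ depending on $N$ and two switches
$\alpha,\delta\in\{0,1\}$. Set
\[
 q=1+\alpha\delta a,\quad t^{-1}=1-\alpha\delta b,\quad
 n=b(1+t^{-1}+\dots+t^{1-N}),\quad \eps=\sqrt{ab},
\]
and $[j]=1+q+\dots+q^{j-1}$. Note that $t^{-N}=1-\alpha\delta n$. A formula with
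a vanishing parameter in a denominator always means its limit. The particles are
denoted $\sigma_1,\dots,\sigma_N$ and the arguments of the generating function
are denoted $y_1,\dots,y_N$. There are three cases.

\begin{itemize}
\item[(M)] \emph{Macdonald case}, $\alpha=\delta=1$. Here $\sigma_i=\xi_i-1$
 with $\xi\in\C^N$, for instance $\xi=\xi^\la$. We put $y_i^\mu=\xi_i^\mu-1$.
\item[(H)] \emph{Heckman--Opdam (matrix product) case}, $\alpha=1$, $\delta=0$.
 Here $P_\mu$ is the Jack polynomial with $\theta=b/a$, $\xi^\vn=(1,\dots,1)$,
 and again $\sigma_i=\xi_i-1$ with $\xi\in\C^N$. We put
 $y^\mu_i=a\mu_i-b(i-1)$.
\item[(J)] \emph{Jack case}, $\alpha=0$, $\delta=1$. Here $P_\la$ and $\xi^\vn$
 are as in (H), $\sigma_i=a\la_i-b(i-1)$ with $\la\in\GT_N$, and $y^\vn=0$.
\end{itemize}

As $N\to\infty$ we assume one of two regimes. In the \emph{real regime},
$a,b\in\mathbb R$, $ab>0$, $a\to a_\infty$, $Nb\to\gamma\ne0$, and $q$ has a
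positive limit. In the \emph{circular regime} we are in case (M) with
$q=t=e^{\ii\varphi}$ and $N\varphi\to2\pi\omega$, $0<\omega<1$; then
$a_\infty=0$ and $Nb\to\gamma=2\pi\ii\omega$. Low, fixed and high temperature
correspond to $a/b\to0$, $a/b\to\mathrm{const}$ and $a_\infty\neq0$. In both
regimes $\eps\to0$, and $n$ has a limit with
\begin{equation}\label{eq_nonres}
 \lim\,(n+a[j])\ne0,\qquad j=0,1,2,\dots.
\end{equation}

Fix $R\ge1$ and let $N\ge R$ be large. Let $\E=\E_N$ be a linear functional on
symmetric polynomials in $\sigma$ of degree at most $R$, with $\E1=1$. The main
example is an expectation. We study
\[
 p_k=b\sum_{i=1}^N\sigma_i^k,\qquad k\ge1 .
\]
The \emph{weight} of a monomial, moment or cumulant with indices
$k_1,\dots,k_r$ is $k_1+\dots+k_r$. Cumulants are denoted by $\kappa$.

\begin{definition}\label{Def_CLT}
The sequence $\E_N$ is \emph{convergent} if $\E p_k$, $k\le R$, and
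$\eps^{-r}\kappa(p_{k_1},\dots,p_{k_r})$, for $r\ge2$ and weight at most $R$,
have finite limits. It \emph{satisfies the CLT} if, in addition, the latter
limits vanish for $r\ge3$.
\end{definition}

For $\alpha=1$, the \emph{$R$--jet} of a symmetric function $f(y)$ is the list
of values $f(y^\mu)$ over partitions with $|\mu|\le R$. We say that $f$
\emph{represents} $\E$ if these values are
\[
 S(\mu):=\E\,\hat P_\mu(\xi).
\]
By \eqref{eq_duality}, in case (M) the function $\E\,\hat P_\la(1+y)$ has this
property. For $\alpha=0$, the $R$--jet is the Taylor polynomial of degree $R$ at
$0$, and $f$ represents $\E$ if its $R$--jet is that of $\E\,\hat P_\la(1+y)$,
the functional being applied coefficientwise (see Lemma \ref{Lem_operators}).

For a function $h$ of one variable put
\begin{equation}\label{eq_X}
 X(h)=b\sum_{i=1}^N\bigl(h(y_i)-h(y_i^\vn)\bigr),\qquad X_j=X(y^j).
\end{equation}
Every symmetric polynomial of degree at most $R$ which vanishes at $y^\vn$ can
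be written uniquely as
\begin{equation}\label{eq_F}
 F=\eps^{-2}X(g)+\Phi(X_1/\eps,\dots,X_R/\eps).
\end{equation}
Here $g$ is a polynomial of degree at most $R$ with $g(0)=0$, and $\Phi$ is a
polynomial of weight at most $R$ with no constant or linear terms.

\begin{definition}\label{Def_appr}
The sequence $\E_N$ is \emph{appropriate} if for large $N$ it is represented by
$e^F$, with $F$ as in \eqref{eq_F}, and the coefficients of $g$ and $\Phi$
converge. It is \emph{CLT--appropriate} if, in addition, the limit of $\Phi$ is
a quadratic form.
\end{definition}

We call $\E_N$ \emph{non-degenerate} if $\alpha=0$, or if $\alpha=1$ and
$\liminf|S((j))|>0$ holds for $j=1$ and, in case $a_\infty\ne0$, for all
$j\le R$. Here $(j)$ is the one--row partition.

\begin{theorem}\label{Th_main}
In each of the cases \textup{(M), (H), (J)} and in each regime, $\E_N$ is
appropriate if and only if it is convergent and non-degenerate. It is
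CLT--appropriate if and only if it satisfies the CLT and is non-degenerate. The
limits are related by \eqref{eq_M} and \eqref{eq_cumulants} below.
\end{theorem}

\begin{remark}
In case (J), $F$ is the Taylor polynomial of the logarithm of the generating
function. For $\alpha=1$ and a probability measure on positive $\xi$ in the real
regime, the proof produces a real $F$. It is then the unique polynomial
interpolating the real numbers $\ln S(\mu)$, cf.\ \cite{Ok}, and non-degeneracy
of a convergent sequence just says that $\lim\frac1N\E\sum_i\xi_i>0$. The limits
of $g$ and $\Phi$ may depend on $R$.
\end{remark}

It is convenient to replace $p_k$ by the variables $m_k$ defined through the
expansion at $z=\infty$
\begin{equation}\label{eq_m}
 (1+\alpha z)\sum_{k\ge0}\frac{m_k}{z^{k+1}}=\alpha+\frac1{\delta n}
 \left(\prod_{i=1}^N\Bigl(1+\delta b\,\frac{1+\alpha\sigma_i}{z-\sigma_i}\Bigr)-1\right).
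\end{equation}

\begin{lemma}\label{Lem_change}
Definition \ref{Def_CLT} is unchanged if the $p_k$ are replaced by the $m_k$.
\end{lemma}
\begin{proof}
Write the product in \eqref{eq_m} as the exponential of a sum and compare
coefficients. We find that $nm_k$ equals $(1+O(b))p_k$ plus a polynomial of
weight at most $k$ in $p_1,\dots,p_{k-1}$, with convergent coefficients. The
inverse substitution has the same form. Being convergent means that for some
convergent constants $e_k$ all moments of $(p_k-e_k)/\eps$ of weight at most $R$
converge. This property is preserved by such substitutions, and the limiting
variables are transformed linearly.
\end{proof}

\subsection{Difference operators}

Let $\tau$ and $\tau'$ be multiplication of $1+\delta y$ by $q$ and by $t^{-1}$:
\[
 \tau y=y+\alpha a(1+\delta y),\qquad \tau'y=y-\alpha b(1+\delta y).
\]
For the moment let $\alpha,\delta$ be generic numbers, with $x_i=1+\delta y_i$,
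$\xi_i=1+\alpha\sigma_i$ and $y^\mu=(\xi^\mu-1)/\delta$. Let $s_i$ exchange
$x_i$ and $x_{i+1}$, and define
\begin{gather*}
 T_i=t+\frac{tx_i-x_{i+1}}{x_i-x_{i+1}}(s_i-1),\qquad
 (\pi f)(x)=f(qx_N,x_1,\dots,x_{N-1}),\\
 Y_1=t^{1-N}T_1\cdots T_{N-1}\pi,\qquad Y_{i+1}=t\,T_i^{-1}Y_iT_i^{-1}.
\end{gather*}
We use the following standard facts on Cherednik operators \cite{BF,Mac2}. The
$Y_i$ commute with each other. The operator $T_i$ commutes with $Y_j$ for
$j\ne i,i+1$ and with symmetric polynomials in $Y_i,Y_{i+1}$. For a symmetric
polynomial $h$ one has $h(Y)P_\la=h(\xi^\la)P_\la$. Put
\[
 L=\frac{Y_1-1}{\alpha},\qquad
 \Sym=\frac{1-t}{1-t^N}\sum_{j=1}^NT_{j-1}\cdots T_1,\qquad H_k=\Sym L^k .
\]
In the variables $y$ we have
\[
 T_i=s_i+\alpha bt\Bigl(\delta+\frac{1+\delta y_i}{y_i-y_{i+1}}(s_i-1)\Bigr),
\]
and $Y_1=1$ at $\alpha=0$. Hence $L$, $\Sym$ and $H_k$ are continuous operators
on entire functions of $y$, and they are holomorphic in $\alpha,\delta$ also at
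$\alpha=0$ and at $\delta=0$. This defines them in our three cases.

\begin{lemma}\label{Lem_operators}
The operators $H_k$ commute on symmetric functions. In cases \textup{(M)} and
\textup{(J)}, $H_k$ multiplies $\hat P_\la(1+y)$ by the value of $m_k$ at $\la$.
In all cases the $(R-k)$--jet of $H_kf$ depends only on the $R$--jet of $f$, and
a symmetric entire function $f$ represents $\E$ if and only if
\begin{equation}\label{eq_moments}
 (H_{k_1}\cdots H_{k_r}f)(y^\vn)=\E\,[m_{k_1}\cdots m_{k_r}]
 \quad\text{for all } r\ge0,\ k_1+\dots+k_r\le R .
\end{equation}
\end{lemma}
\begin{proof}
First let $\alpha,\delta$ be generic. For symmetric $f$ we have $T_if=tf$, so
$T_i(s-Y_{i+1})f=(ts-Y_i)f$. Multiplying by $(s-Y_i)^{-1}(s-Y_{i+1})^{-1}$,
expanded at $s=\infty$, and iterating, we get
\[
 T_{j-1}\cdots T_1\frac1{s-Y_1}f=\frac1{s-Y_j}\prod_{l<j}\frac{ts-Y_l}{s-Y_l}\,f .
\]
The sum over $j$ telescopes:
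\[
 \Sym\frac1{s-Y_1}f=\frac1{(t^N-1)s}\left(\prod_{l=1}^N\frac{ts-Y_l}{s-Y_l}-1\right)f .
\]
For $f=P_\la$ and $s=1+\alpha z$ this is \eqref{eq_m}, which proves the
eigenrelation and commutativity. Case (J) is the limit $\alpha\to0$.

Let $\alpha=1$. Expand $m_k\hat P_\nu(\xi)=\sum_\mu c_\mu\hat P_\mu(\xi)$, where
$|\mu|\le|\nu|+k$. By the eigenrelation and \eqref{eq_duality},
\begin{equation}\label{eq_one_step}
 (H_kf)(y^\nu)=\sum_\mu c_\mu f(y^\mu)
\end{equation}
for $f=\hat P_\la(x)$. By density this holds for all symmetric entire $f$. By
continuity it extends to (H), which is the limit $\delta\to0$, and to the
circular regime, where $P_\mu(\xi^\vn)\ne0$ for bounded $|\mu|$ and large $N$.
Iterating \eqref{eq_one_step}, the left side of \eqref{eq_moments} equals
$\sum h_\mu f(y^\mu)$, where $m_{k_1}\cdots m_{k_r}=\sum h_\mu\hat P_\mu$. These
products form a basis of symmetric polynomials of degree at most $R$, and the
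claim follows.

Let $\alpha=0$. Then $L$ is built from first derivatives and divided
differences, so it lowers the order of vanishing at $0$ by at most one, while
$\Sym$ is an average of permutations. Thus the left sides of \eqref{eq_moments}
are functionals on $R$--jets. On $\hat P_\la$ they give the linearly independent
functions $m_{k_1}\cdots m_{k_r}$ of $\la$, so they form a basis of the dual
space. In particular, the $R$--jet of $\hat P_\la(1+y)$ is a symmetric
polynomial of degree at most $R$ in $\sigma$. Applying $\E$ gives the claim.
\end{proof}

\subsection{Expansion of the operators}

We now pass to the coordinates $X_j$. Let $\mathcal E_\rho$ be the Banach space
of sequences $X=(X_j)_{j\ge1}$ with $\sup_j|X_j|\rho^{-j}<\infty$. Such a
sequence acts on $h=\sum h_jy^j$, holomorphic in a disc of radius larger than
$\rho$, by $X(h)=\sum_{j\ge1}h_jX_j$. This agrees with \eqref{eq_X}. Call a
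function $\phi(w;X)$ \emph{admissible} if for every $\rho$ it is holomorphic on
$\C\times\mathcal E_\rho$ and bounded on bounded sets. For families we require
this jointly with the parameters, locally uniformly in them. Put
\begin{gather*}
 D_y(h)=Dh(y)=\frac{h(\tau y)-h(y)}{\alpha a},\qquad
 \chi_y(u)=\frac1{\alpha b}\ln\Bigl(1+\alpha b\,\frac{1+\delta u}{y-u}\Bigr),\\
 \Y(y;X)=\Bigl(1+\frac{\alpha n}y\Bigr)e^{\alpha X(\chi_y)}.
\end{gather*}
Contour integrals include the factor $\frac1{2\pi\ii}$ and, unless stated
otherwise, run over sufficiently large circles.

\begin{lemma}\label{Lem_Fock}
On functions $\phi(y_1;X)$, with $\phi$ admissible and $X$ given by
\eqref{eq_X}, our operators act as
\begin{align}
 (1+\alpha L)\phi(w;X)&=\oint\Y(y;X)\,\phi(\tau y;X+\alpha\eps^2D_y)\frac{dy}{y-\tau'w},
 \label{eq_L}\\
 \Sym\phi(X)&=\oint\left(\delta+(1-\alpha\delta n)\,
 \frac{1-\Y(\tau'y;X)^{-1}}{\alpha n}\right)\phi(y;X)\frac{dy}{1+\delta y}.\label{eq_Sym}
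\end{align}
For $\alpha=0$, $L$ is the $\alpha$--derivative of the right side of \eqref{eq_L}.
\end{lemma}
\begin{proof}
Since $\tau'y_i^\vn=y_{i+1}^\vn$, we have
$\Y(y;X)=\prod_i\frac{y-\tau'y_i}{y-y_i}$. The definition of $T_i$ gives
\[
 T_i\frac1{z-x_{i+1}}=\frac1{z-x_i}\cdot\frac{tz-x_{i+1}}{z-x_{i+1}},\qquad
 T_i\frac{x_i}{z-x_i}=\frac{x_{i+1}}{z-x_{i+1}}\cdot\frac{z-tx_i}{z-x_i}.
\]
Also, $T_i$ commutes with multiplication by functions symmetric in
$x_i,x_{i+1}$. Iterating the first identity, we get
\[
 t^{1-N}T_1\cdots T_{N-1}\frac1{y-y_N}=\frac{\Y(y;X)}{y-\tau'y_1}.
\]
As $\pi\phi=\oint\phi(\tau y;X+\alpha\eps^2D_y)\frac{dy}{y-y_N}$, this proves
\eqref{eq_L}. Iterating the second identity and summing, we get
\[
 \Sym\frac{1+\delta y_1}{y-y_1}=(1-\alpha\delta n)\frac{1-\Y(\tau'y;X)^{-1}}{\alpha n}.
\]
Together with $\Sym1=1$ this determines $\Sym\frac1{y-y_1}$, and \eqref{eq_Sym}
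follows from Cauchy's formula. These identities are continuous in $\alpha$ and
$\delta$, so they hold in all three cases.
\end{proof}

The number $N$ has disappeared from these formulas. From now on we regard
$a,b,n,\eps$ as independent complex parameters with $|b|<\frac12$, $n\ne0$. For
a polynomial $g$ put $c=e^{\alpha Dg}$ and $C=(c-1)/\alpha$, and define
\begin{gather}
 \mathcal L\phi(w)=\frac{c(w)\phi(\tau w)-\phi(w)}\alpha
 +n\,\frac{c(w)\phi(\tau w)-c(0)\phi(\tau0)}w,\notag\\
 M_k(g)=(\mathcal L^k1)(-\alpha n),\qquad
 v_k(h)=\frac d{ds}M_k(g+sh)\Big|_{s=0}.\label{eq_M}
\end{gather}
For $\alpha=0$ the first term of $\mathcal L\phi$ is $C\phi+a(1+\delta w)\phi'$.
We write $\partial_v$ for the derivative in $X$ in the direction $v$.

\begin{proposition}\label{Prop_expansion}
Let $F$ be as in \eqref{eq_F}, but with $g$ and $\Phi$ of any fixed degrees.
There are holomorphic functions $\widetilde M_k(a,b,n,g)$, equal to $M_k(g)$ at
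$b=0$, such that
\begin{equation}\label{eq_centered}
 \left(\prod_{i=1}^r\frac{H_{k_i}-\widetilde M_{k_i}}\eps\;e^F\right)(y^\vn)
\end{equation}
extends holomorphically in $a,b,n,\eps,g,\Phi$ to $\eps=0$. At $b=\eps=0$ it
equals
\[
 (A_{k_1}\cdots A_{k_r}e^\Phi)(0),\qquad A_k=X(u_k)+\partial_{v_k},
\]
where the linear forms $X(u_k)$ depend only on $a,n,g$.
\end{proposition}
\begin{proof}
Conjugate by $\exp(\eps^{-2}X(g))$ and take $X/\eps$ as the new variable, again
called $X$. Then $e^F$ becomes $e^{\Phi}$, the right side of \eqref{eq_L}
becomes
\begin{equation}\label{eq_L_conj}
 \oint\Y(y;\eps X)\,c(y)\,\phi(\tau y;X+\alpha\eps D_y)\frac{dy}{y-\tau'w},
\end{equation}
and $\Y(\,\cdot\,;X)$ is replaced by $\Y(\,\cdot\,;\eps X)$ in \eqref{eq_Sym}.

For bounded $w$ and $X\in\mathcal E_\rho$ we can use one fixed circle. On it
$X(\chi_y)$ is a bounded linear form, and $D_y$ is bounded in some
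$\mathcal E_{\rho'}$. So $L$ and $\Sym$ map admissible families to admissible
families, including at $\eps=0$. The expression \eqref{eq_L_conj} is holomorphic
in $\alpha$ as well, which covers $\alpha=0$.

At $\eps=0$ the operator $L$ acts on $w$ only, and $\Sym$ is the evaluation at
the point $w$ with $\tau'w=-\alpha n$. Hence on functions of $X$ the operator
$H_k$ becomes multiplication by a constant $\widetilde M_k$. If also $b=0$, then
$L=\mathcal L$ and $\widetilde M_k=M_k$. It follows that
$(H_k-\widetilde M_k)/\eps$ preserves admissible families. The point $y^\vn$ is
$X=0$, so the first claim is proved.

The value of $(H_k-\widetilde M_k)/\eps$ at $\eps=0$ is the $\eps$--derivative
of $\Sym L^k$. In this derivative each of the $k+1$ factors contributes, under
the integrals, a multiplication by a linear form in $X$ or a derivative
$\partial_{D_y}$. The result therefore has the form $X(u_k)+\partial_v$.
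Finally, conjugating by $e^{X(h)}$ amounts to replacing $g$ by $g+\eps h$.
Applying the operator to $e^{X(h)}$ at $X=0$ and $b=0$ thus gives
$v(h)=v_k(h)$.
\end{proof}

\subsection{Triangularity}

In this subsection $b=0$, and $a,n$ take their limiting values. Set
$z_j=\tau^j0=\alpha a[j]$ and $N_j(y)=\prod_{i=0}^{j-1}(y-z_i)$. Formula
\eqref{eq_M} defines $M_k$ for any entire function $C$, with $c=1+\alpha C$. Let
$C_0,C_1,\dots$ be the Newton coefficients of $C$, so that
$C-\sum_{j<k}C_jN_j$ is divisible by $N_k$. Put
\[
 r_j=c(z_{j-1})\,q^{j-1}(n+a[j]).
\]

\begin{lemma}\label{Lem_triangular}
We have
\[
 M_k=r_1\cdots r_{k-1}\,C_{k-1}+(\text{a polynomial in }C_0,\dots,C_{k-2}).
\]
If $C$ comes from a polynomial $g$, then $v_k(N_j)=0$ for $j>k$, and
$v_k(N_k)\ne0$.
\end{lemma}
\begin{proof}
For $j\ge1$ let $B_j=(y+\alpha n)N_j/y$, and let $I_j$ be the ideal of entire
multiples of $B_j$. Note that $(1+\alpha\mathcal L)\phi$ is obtained from
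$(1+\alpha n/y)c(y)\phi(\tau y)$ by removing the pole at $0$. Since
$\tau y-z_i=q(y-z_{i-1})$, for $j\ge2$ we get
\[
 \mathcal L(B_j\psi)=B_{j-1}(y)\,
 \frac{q^{j-1}(\tau y+\alpha n)c(y)\psi(\tau y)-(y-z_{j-1})\psi(y)}\alpha .
\]
At $y=z_{j-1}$ the fraction equals $r_j\psi(z_j)$. Directly from the definition,
$\mathcal L(B_1\psi)$ takes the value $r_1\psi(z_1)$ at $-\alpha n$. By
continuity in $\alpha$, both statements also hold at $\alpha=0$.

Vary $C$ in a direction $N_j\psi$ with $j\ge1$. The variation of $\mathcal L$ is
the map $\dot{\mathcal L}\phi=B_j\psi\cdot(\phi\circ\tau)$, with values in
$I_j$. The variation of $M_k$ is
\[
 \sum_{i=0}^{k-1}(\mathcal L^i\dot{\mathcal L}\mathcal L^{k-1-i}1)(-\alpha n).
\]
Elements of $I_1$ vanish at $-\alpha n$. So this sum is zero for $j\ge k$, and
equals $r_1\cdots r_{k-1}\psi(z_{k-1})$ for $j=k-1$. Together with $M_1=C(0)$
this proves the first claim. Next,
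\begin{equation}\label{eq_DN}
 DN_j=[j]\,(1+\delta y)N_{j-1},
\end{equation}
and a variation $h$ of $g$ produces the variation $c\,Dh$ of $C$. Hence
$v_k(N_j)=0$ for $j>k$, and
$v_k(N_k)=r_1\cdots r_{k-1}\,c(z_{k-1})[k]q^{k-1}$. This is non-zero by
\eqref{eq_nonres}.
\end{proof}

\subsection{Proof of Theorem \ref{Th_main}}

Let $d$ be the number of non-empty partitions of size at most $R$. The pairs
$(g,\Phi)$ in \eqref{eq_F} form a space $\C^d$. For each pair, $e^F$ represents
a unique functional. Let $\Theta_N(g,\Phi)\in\C^d$ list its means $\E m_k$ and
its cumulants $\eps^{-r}\kappa(m_{k_1},\dots,m_{k_r})$, $r\ge2$, of weight at
most $R$. By Lemma \ref{Lem_operators} and Proposition \ref{Prop_expansion}, the
maps $\Theta_N$ are holomorphic and converge locally uniformly to a map
$\Theta$.

\emph{Step 1: the limiting map.} The limiting means are $M_k(g)$. The moments
\eqref{eq_centered} are symmetric in the $k_i$, so in the limit we may
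symmetrize the product of the $A_k$. Put $u=\sum s_ku_k$ and $v=\sum s_kv_k$.
Since $[\partial_v,X(u)]=v(u)$, as formal series in $s$ we have
\[
 \bigl(e^{X(u)+\partial_v}e^\Phi\bigr)(0)=\exp\bigl(\tfrac12v(u)+\Phi(v)\bigr).
\]
Thus, up to weight $R$, the limits of the rescaled cumulants of order at least
two have the generating function
\begin{equation}\label{eq_cumulants}
 \frac12\sum_{k,l}s_ks_l\,v_k(u_l)+\Phi\Bigl(\sum_ks_kv_k\Bigr).
\end{equation}

Write $\Phi$ as a polynomial in $X(N_1),\dots,X(N_R)$, giving $X(N_j)$ weight
$j$. In \eqref{eq_cumulants} this variable is replaced by
$\sum_{k\ge j}v_k(N_j)s_k$. By Lemma \ref{Lem_triangular}, this substitution,
followed by truncation at weight $R$, is a linear bijection which preserves the
degree of polynomials. The Jacobian matrix $(v_k(N_j))$ of $g\mapsto(M_k)$ is
invertible as well. We draw three conclusions.
\begin{enumerate}
\item The Jacobian of $\Theta$ is invertible everywhere.
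\item For given $g$, all values of the cumulants are attained by some $\Phi$.
\item The cumulants of order at least three vanish exactly when $\Phi$ is
 quadratic.
\end{enumerate}

\emph{Step 2: appropriate implies convergent.} This follows from
$\Theta_N\to\Theta$ and Lemma \ref{Lem_change}. For $\alpha=1$ we have
$X(h)=b(h(z_j)-h(0))=O(\eps^2)$ at the point $y^{(j)}$. So $F$ is bounded there,
which gives non-degeneracy.

\emph{Step 3: solving for $g$.} Let $\E_N$ be convergent and non-degenerate. We
look for $g$ with $M_k(g)=\lim\E m_k$ for $k\le R$. By Lemma
\ref{Lem_triangular} we can solve successively for $C_0,\dots,C_{R-1}$, provided
that each of the values $c(z_0),\dots,c(z_{R-1})$ obtained along the way is
non-zero. For $\alpha=0$ we have $c=1$. For $\alpha=1$ and $a_\infty=0$, all
$z_j$ are $0$, and $c(0)=1+\lim\E m_1=\lim S((1))\ne0$.

Suppose $\alpha=1$ and $a_\infty\ne0$, so that we are in the real regime. By
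\cite[VI.(2.9), (4.9)]{Mac}, $P_{(k)}(\xi)$ is proportional to the coefficient
of $w^k$ in
\begin{equation}\label{eq_row}
 \exp\left(\sum_{j\ge1}\frac{w^j}j\,\frac{1-t^j}{1-q^j}\sum_i\xi_i^j\right),
\end{equation}
where the fraction means $\theta$ in case (H). It follows that $\hat P_{(k)}$ is
a polynomial in $m_1,\dots,m_k$ which converges to a polynomial $\Pi_k$. Hence
$\lim S((k))=\Pi_k(\lim\E m_1,\dots,\lim\E m_k)$. Apply this to the functional
represented by $\exp(\eps^{-2}X(g))$, which is convergent by Step 2. We get
\[
 \Pi_k(M_1,\dots,M_k)=\exp\frac{g(z_k)-g(0)}a=c(z_0)\cdots c(z_{k-1}).
\]
Both ends are polynomials in $C_0,\dots,C_{k-1}$, so this identity holds for all
$C$. Therefore at the $k$th step of our solution
$c(z_0)\cdots c(z_{k-1})=\lim S((k))\ne0$, as needed.

Now choose, by Hermite interpolation, a polynomial $\ell$ with
$(e^{\alpha\ell}-1)/\alpha\equiv C$ modulo $N_R$. By \eqref{eq_DN}, and because
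$1+\delta y$ is invertible modulo $N_R$, there is $g$ in the span of
$N_1,\dots,N_R$ with $Dg\equiv\ell$ modulo $N_R$. This is the required $g$.

\emph{Step 4: convergent implies appropriate.} Let $\mathbf w_N\in\C^d$ list the
means and rescaled cumulants of the $m_k$ under $\E_N$. By Step 3 and (2),
$\lim\mathbf w_N=\Theta(g,\Phi)$ for some $(g,\Phi)$. By (1) and the inverse
function theorem, for large $N$ the equation $\Theta_N(g_N,\Phi_N)=\mathbf w_N$
has a unique solution near $(g,\Phi)$, and this solution tends to $(g,\Phi)$.
The corresponding $e^F$ satisfies \eqref{eq_moments}, so it represents $\E_N$.
The statement about the CLT follows from (3). \qed

\smallskip

For a probability measure on positive $\xi$ in the real regime, the numbers
$c(z_j)$ are positive. So $(g,\Phi)$ can be taken real, and then $(g_N,\Phi_N)$
is real by uniqueness. Moreover, all terms in \eqref{eq_row} are positive. For
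$a_\infty\neq0$ this gives
$S((k))\ge\mathrm{const}\cdot(\frac1N\E\sum\xi_i)^k$. This justifies the remark
after Theorem \ref{Th_main}.

\subsection{Closed formulas at low and fixed temperature}

Let $\alpha=1$ and $a_\infty=0$, and let $\E_N$ be non-degenerate and satisfy
the CLT for every $R$. Put $\m_k=\lim\frac1N\E\sum_i\xi_i^k$. Define $\nu_k$ by
\eqref{eq_nu} in case (M) and by $\nu_k=\m_k$ in case (H). Introduce the formal
series
\begin{gather*}
 \Psi(s)=\sum_{k\ge1}\nu_ks^{-k},\qquad
 \Gamma_\nu(s,s')=\ln\left(\nu_1\frac{1/\Psi(s)-1/\Psi(s')}{s-s'}\right),\\
 \Gamma(s,s')=\sum_{k,l\ge1}\frac{s^{-k}s'^{-l}}{kl}\,
 \lim_{N\to\infty}\frac ba\,\kappa\Bigl(\sum_i\xi_i^k,\sum_i\xi_i^l\Bigr).
\end{gather*}
Let $\mathcal S_\nu$ be the $S$--transform of \cite{V}, so that
$\mathcal S_\nu(\Psi(s))=\frac{1+\Psi(s)}{s\Psi(s)}$. Define a power series
$\mathcal Q$ by
\begin{equation}\label{eq_Q}
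 \Gamma(s,s')=\Gamma_\nu(s,s')+\mathcal Q(\Psi(s),\Psi(s')).
\end{equation}

\begin{proposition}\label{Prop_formulas}
Write the limit of $\Phi$ as $\frac12\sum Q_{jk}X_jX_k$ with $Q_{jk}=Q_{kj}$.
Modulo terms of total degree at least $R$,
\[
 c(nz)=\frac1{\mathcal S_\nu(z)},\qquad
 \sum_{j,k}Q_{jk}(nz)^j(nz')^k=\mathcal Q(z,z').
\]
\end{proposition}
\begin{proof}
Put $s=1+z$ in \eqref{eq_m} and let $\mathcal Y(s)=n(s\sum m_kz^{-k-1}-1)$. The
coefficient of $s^{-k}$ in
\[
 W(s)=\delta^{-1}\ln(1+\delta\mathcal Y(s))
\]
is $(1+O(b))\,b\sum_i\xi_i^k$. In particular, the limit of $\mathcal Y$ is
$n\Psi$.

We must compute $M_k$, $u_k$ and $v_k$ at $a=b=0$. Let $Z$ be the Toeplitz
operator sending $\phi$ to the entire part of $\Y(y;X)c(y)\phi(y)$, with $X$ as
a parameter. By \eqref{eq_L_conj}, $\Sym(Z-1)^k1=M_k+X(u_k)+O(X^2)$. We
substitute these quantities for $m_k$ in $\mathcal Y$ and $W$. All coefficients
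are holomorphic in $n\ne0$, so we may assume $|n|<\frac14$ and
$X\in\mathcal E_{1/4}$, and shrink the contours to $|y|=\frac12$. For $\delta=1$
no pole is crossed in \eqref{eq_Sym}, because $\Y(-1;X)=1-n$. Then
\[
 \Sym\phi=-\frac{1-\delta n}n\oint\frac{\phi(y)}{\Y(y;X)}\frac{dy}{1+\delta y}.
\]

For large $s$ factor $s-\Y c=f_+f_-$ on the circle. Here $f_+$ is holomorphic
and non-zero inside, $f_-$ is holomorphic and non-zero outside, and
$f_-(\infty)=1$. Then $(s-Z)^{-1}1=1/f_+$, and
\[
 \frac s{\Y f_+}=\frac c{f_+}+\frac{f_-}\Y .
\]
The first term integrates to zero. Taking residues outside the circle in the
second, we get $\mathcal Y=f_-(-1)-1$ for $\delta=1$ and
$\mathcal Y=-\oint f_-\,dy$ for $\delta=0$. In both cases
\begin{equation}\label{eq_Szego}
 W(s)=-\oint\ln\Bigl(1-\frac{\Y(y;X)c(y)}s\Bigr)\frac{dy}{1+\delta y}.
\end{equation}

At $X=0$ we have $f_-=1-y(s)/y$, where $y(s)$ is the small root of
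$\Lambda(y):=(1+n/y)c(y)=s$. So $\mathcal Y(s)=y(s)$, and $y(s)$ agrees with
$n\Psi(s)$ through the order $s^{-R}$. This gives the formula for $c$.

Let $v_s$ and $X(u_s)$ be the differentials of \eqref{eq_Szego} in $g$ and in
$X$ at $X=0$. Residues at $y=y(s)$ and $y=w$ give
\[
 v_s(h)=-s\,\partial_sh(y(s)),\qquad
 u_s(w)=\frac s{s-\Lambda(w)}-\frac{s\,y'(s)}{y(s)-w}+\mathrm{const}.
\]
By \eqref{eq_cumulants}, the limit of $\eps^{-2}\kappa(W(s),W(s'))$ is, up to
weight $R$,
\[
 ss'\,\partial_s\partial_{s'}\left(\ln\frac{y(s)-y(s')}{s-s'}
 +\sum_{j,k}Q_{jk}\,y(s)^jy(s')^k\right).
\]
The same limit equals $ss'\partial_s\partial_{s'}\Gamma$. The terms of
$\Gamma_\nu$ of total degree less than $R$ involve only $\nu_1,\dots,\nu_R$, and
$\Gamma_\nu$ has no terms depending on one variable only. This gives the formula
for $Q$.
\end{proof}

\section{Multi--level and two--sided versions}\label{Sec_ext}

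\subsection{Markov chains on signatures}

Consider case (M) or (J) in the real regime. Let $N=N_1\ge\dots\ge N_r$ with
$N_ib\to\gamma_i\ne0$; in this subsection $N_i$ denotes an integer. Let $\la^1$
be a random element of $\GT_{N_1}$ with finite moments. For $2\le i\le r$ let
$S_i$ be the generating function of a finitely supported measure on $\GT_{N_i}$.
Define transition weights from $\GT_{N_{i-1}}$ to $\GT_{N_i}$ by
\[
 S_i(x_1,\dots,x_{N_i})\,
 \hat P_\la(x_1,\dots,x_{N_i},\xi^\vn_{N_i+1},\dots,\xi^\vn_{N_{i-1}})
 =\sum_\mu\mathfrak p_i(\la\to\mu)\hat P_\mu(x_1,\dots,x_{N_i}).
\]
They sum to one. By the branching and Pieri rules they are non-negative, for
example, if $S_i=1$ or if $S_i$ is proportional to a power of
$\prod_j(1+\kappa_0x_j)$ with $\kappa_0>0$. Let $\la^1,\dots,\la^r$ be the
resulting chain.

\begin{theorem}\label{Th_chain}
Suppose that the law of $\la^1$ and the measures defining $S_2,\dots,S_r$ are
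non-degenerate and satisfy the CLT for every $R$. Then all $\E p_k(\la^i)$
converge, and the variables $(p_k(\la^i)-\E p_k(\la^i))/\eps$ converge jointly,
in the sense of moments, to a Gaussian family.
\end{theorem}
\begin{proof}
By the eigenrelation, a joint moment of the $m_k(\la^i)$ is computed as follows.
Apply the operators $H_k$ of level $1$ to the generating function of $\la^1$,
freeze the extra variables, multiply by $S_2$, apply the operators of level $2$,
and so on; finally, evaluate at $y^\vn$. By Lemma \ref{Lem_operators}, a moment
of weight $R$ depends only on the $R$--jets of the generating functions. By
Theorem \ref{Th_main} we may replace these by $e^{F_1},\dots,e^{F_r}$, with data
$(g_i,\Phi_i)$.

Freezing variables does not change \eqref{eq_X}; it changes only the parameter
$n$. We can therefore apply the proof of Proposition \ref{Prop_expansion} at
each level $i$, with $g=g_1+\dots+g_i$. The rescaled centered moment converges
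to a product of operators $A_k^{(i)}$ and of multiplications by $e^{\Phi_i}$,
applied to $1$ and evaluated at $X=0$. Move the exponentials to the left. Since
the $\Phi_i$ are quadratic, each $A_k^{(i)}$ remains the sum of a linear form
and a derivative. The limit is then given by Wick's formula. The argument of
Lemma \ref{Lem_change} returns us to the $p_k$.
\end{proof}

\subsection{Particles on the unit circle}

In the circular regime a CLT for real observables also requires negative powers.
Put $p_k=b\sum_i\xi_i^k$ for $0<|k|\le R$, with weight $|k|$. Monomials of
weight at most $R$ in these variables form a basis of the span of the $s_\mu$
with $\mu\in\GT_N$, $\sum_i|\mu_i|\le R$. We take $\E$ defined on this span, and
define jets and $S(\mu)$ using all such $\mu$.

Let $n_\infty=\lim n$. For $1\le j\le R$ fix a polynomial $e_j$ equal to $y^j$
modulo $y^{R+1}$ and to $0$ modulo $(y+n_\infty)^{R+1}$. Fix also $e_{-j}$ equal
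to $(y+n_\infty)^j$ modulo $(y+n_\infty)^{R+1}$ and to $0$ modulo $y^{R+1}$. In
\eqref{eq_F} we now take $g$ in the span of the $e_j$, and $\Phi$ a polynomial
of weight at most $R$ in the $X(e_j)/\eps$, again without constant or linear
terms.

\begin{proposition}\label{Prop_circle}
With these conventions Theorem \ref{Th_main} holds, non-degeneracy meaning that
$\E p_1$ and $\E p_{-1}$ stay away from zero.
\end{proposition}
\begin{proof}
Let $H_{-k}$ be the operator $H_k$ built from the parameters $q^{-1},t^{-1}$ in
the variables $\bar y_i=t^{N-1}(1+y_i)-1$. It multiplies $s_\la$ by $m_{-k}$,
the polynomial $m_k$ for these parameters evaluated at $(\xi^\la)^{-1}$. Formula
\eqref{eq_one_step} holds for all $H_{\pm k}$, with signatures in place of
partitions, by the same use of \eqref{eq_duality}. Hence \eqref{eq_moments}
holds with indices of both signs.

The point $y^\vn$ is, up to a permutation, also the base point for the inverted
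parameters. The number $\eps^2$ is unchanged, and the new coordinates are
$\bar X(h)=-t\,X(h\circ\bar y)$. This is a bounded linear change of variables
between spaces $\mathcal E_\rho$. It is holomorphic in the parameters, since
$t^{N-1}=(1-b)/(1-n)$ and $n_\infty\ne1$. So Proposition \ref{Prop_expansion}
holds for products of the $H_{\pm k}$.

As $a_\infty=0$, Lemma \ref{Lem_triangular} shows that $M_k$ depends only on the
Taylor coefficients of $g$ of orders $1,\dots,k$ at $0$. Likewise, $M_{-k}$
depends only on those at $-n_\infty$, where the limit of $\bar y$ vanishes. Thus
the matrix $(v_k(e_j))$ consists of two triangular blocks with non-zero
diagonals. Step 3 of the proof of Theorem \ref{Th_main} applies to each block
separately. Steps 1, 2 and 4 are unchanged, with $e_j$ in place of $N_j$.
\end{proof}

\section{Application to products}\label{Sec_appl}

\subsection{Macdonald, Jack and matrix products}

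The \emph{product} of two functionals $\E'$ and $\E''$ is the functional whose
generating function is the product of theirs. For $\alpha=1$ this means
$S(\mu)=S'(\mu)S''(\mu)$. In cases (M) and (J), the product of two deterministic
signatures is the distribution $\mathfrak p(\la)$ defined by
\[
 \hat P_{\la'}\hat P_{\la''}=\sum_\la\mathfrak p(\la)\hat P_\la .
\]
In case (H) it is the $\beta$--multiplication of \cite{GM}. For
$\theta=\frac12,1,2$ the latter is the law of the spectrum of $AUBU^*$, where
$A,B$ are positive definite and $U$ is Haar distributed over the real, complex
or quaternion numbers.

\begin{theorem}\label{Th_product}
Suppose that $\E'_N$ and $\E''_N$ are non-degenerate and satisfy the CLT for
every $R$. Then so does their product, in each case and at any temperature. Its
limits are given by \eqref{eq_M} and \eqref{eq_cumulants} with $g=g'+g''$ and
$\Phi=\Phi'+\Phi''$. If $\alpha=1$ and $a_\infty=0$, then in the notation of
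\eqref{eq_Q}
\[
 \nu=\nu'\boxtimes\nu'',\qquad \mathcal Q=\mathcal Q'+\mathcal Q''.
\]
\end{theorem}
\begin{proof}
By Theorem \ref{Th_main} the factors are represented by $e^{F'}$ and $e^{F''}$.
The product is represented by $e^{F'+F''}$, so it is CLT--appropriate, and
Theorem \ref{Th_main} applies in the other direction. Since $c=c'c''$ and the
coefficients $Q_{jk}$ add, the last claim follows from Proposition
\ref{Prop_formulas} and the multiplicativity of the $S$--transform.
\end{proof}

The theorem applies to deterministic configurations with convergent moments and,
for $\alpha=1$, with positive $\xi_i$ and a non-zero limiting mean; for these
$\Gamma'=\Gamma''=0$. In particular, $\beta$--multiplication converges to free
multiplicative convolution whenever $\beta N\to\infty$, and its covariance
depends on $\beta$ only through the factor $2/\beta$. In case (J) with $a=1$ and
$\theta N\to\gamma$, we obtain Gaussian fluctuations of order $N^{-1/2}$ for the
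empirical moments, complementing the Law of Large Numbers of \cite{CD}.

\subsection{Fusion rules: proof of Theorem \ref{Th_fusion}}

We are in the circular regime. Fix $R$. For large $N$, every $\mu$ with
$\sum|\mu_i|\le R$ lies in $\mathcal A$, so \eqref{eq_fusion} applies at
$x=\xi^\mu$. By homogeneity, the ratio of the $d$'s in \eqref{eq_fusion_prob}
equals $s_\la(\xi^\vn)/(s_{\la'}(\xi^\vn)s_{\la''}(\xi^\vn))$ whenever the fusion
coefficient is non-zero. Hence \eqref{eq_fusion} and \eqref{eq_duality} give
\[
 \E\,\hat P_\mu(\xi^\la)=\hat P_\mu(\xi^{\la'})\,\hat P_\mu(\xi^{\la''}).
\]
In other words, the law of $\la$ is the product of two deterministic functionals.

More generally, assign arbitrary complex values $p'_k$, $0<|k|\le R$, to the
generators, and let $\E'$ evaluate polynomials at these values. Define $\E''$ in
the same way. All cumulants of order at least two vanish for $\E'$ and $\E''$.
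If the values are fixed and $p'_{\pm1},p''_{\pm1}\ne0$, then both sequences are
CLT--appropriate by Proposition \ref{Prop_circle}. So is their product, which
therefore satisfies the CLT. By Proposition \ref{Prop_formulas}, applied to
positive powers, its limit obeys $\nu=\nu'\boxtimes\nu''$ through order $R$.

For each $N$, the means and rescaled cumulants of the product are polynomials in
$(p'_k,p''_k)$ of degree bounded independently of $N$. We have shown that they
converge pointwise on an open set. Hence their coefficients converge. The
conclusions of the previous paragraph therefore hold for all convergent
sequences of values, including those with vanishing first moments. In particular
they hold for the values given by $\la'$ and $\la''$.

Since $R$ is arbitrary and $\eps^2/b^2=a/b\to1$, the centered sums
$\sum_i(\xi_i^\la)^k$, $k\in\mathbb Z$, are asymptotically jointly Gaussian in
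the sense of moments. The sums with indices $k$ and $-k$ are complex conjugates,
so their variances are bounded. Thus all moments of the empirical measure
converge in probability. Its limit $\m$ is determined by $\nu(\m)$, because
\eqref{eq_nu} is an invertible triangular relation. \qed

\end{document}
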